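# Two phase transitions in the asymmetric Ashkin–Teller model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ashkin–Teller model has three coupling constants, one for each of two Ising spins and one for their product. Wegner, and Wu and Lin, predicted that on the square lattice it has two phase transitions unless the two largest couplings are equal. Aoun, Dober and Glazman proved this for ferromagnetic couplings of which two coincide. We prove it for all ferromagnetic couplings, and show that the self-dual point lies strictly between the two transitions. For couplings of arbitrary sign, we prove that a partially ordered phase exists if and only if one coupling is strictly the largest in absolute value.

The main step is a rigorous derivation of Baxter's formula for the interfacial tension of the associated eight-vertex model. Reflection positivity then converts positivity of the tension into a finite-size criterion.

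## 1 Introduction

Ashkin and Teller [AT43] proposed their four-state model in 1943, and Fan [Fan72] rewrote it in terms of Ising spins. We realise the square lattice as $\mathbb L=\{(i,j)\in\mathbb Z^2: i+j\text{ even}\}$, with edges along the diagonals of unit squares. Each vertex carries spins $\sigma^1,\sigma^2\in\{\pm1\}$, and we put $\sigma^3=\sigma^1\sigma^2$. The Ashkin–Teller (AT) measure on a finite subgraph $\Omega$ is
$$
\mathsf{AT}_{\Omega,\beta}(\sigma)\propto\exp\Big[\beta\sum_{vv'\in E_\Omega}\big(J_1\sigma^1_v\sigma^1_{v'}+J_2\sigma^2_v\sigma^2_{v'}+J_3\sigma^3_v\sigma^3_{v'}\big)\Big].
$$
Let $\partial\Omega$ be the set of vertices of $\Omega$ incident to an edge outside $\Omega$. The *plus* measure is obtained by conditioning on $\sigma^1=\sigma^2=1$ on $\partial\Omega$. A *state* is a subsequential limit of the free or the plus measures as $\Omega\nearrow\mathbb L$. The spin $\sigma^i$ is *ordered* in a state if $\inf_{v,v'}\langle\sigma^i_v\sigma^i_{v'}\rangle>0$.

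The three spins can be permuted, and flipping two of them on a sublattice changes the signs of two couplings. We therefore lose nothing by assuming throughout that
$$J_1\ge J_2\ge |J_3|.$$
Given $\sigma^3$, the field $\sigma^1$ is an Ising model with couplings $\beta(J_1\pm J_2)\geq0$. Given $\sigma^1$, the field $\sigma^2$ is an Ising model with couplings $\beta(J_2\pm J_3)\geq 0$. Their conditional correlations are nonnegative, so in every state
$$
\langle\sigma^1_v\sigma^1_{v'}\rangle\ge\langle\sigma^2_v\sigma^2_{v'}\rangle\ge|\langle\sigma^3_v\sigma^3_{v'}\rangle|. \tag{1}
$$

Set $w_1=e^{-2\beta(J_2+J_3)}$, $w_2=e^{-2\beta(J_1+J_3)}$ and $w_3=e^{-2\beta(J_1+J_2)}$. The model is self-dual on the surface
$$w_1+w_2+w_3=1. \tag{SD}$$
If $J_2+J_3>0$, this equation has a unique solution $\beta_{\rm sd}$.

Consider first the ferromagnetic case $J_3\ge0$. By the GKS inequalities [KS68], the plus state is unique and its correlations increase with $\beta$. Let $\beta_c^i$ be the infimum of the $\beta$ at which $\sigma^i$ is ordered in this state. GKS also gives $\langle\sigma^3_v\sigma^3_{v'}\rangle\ge\langle\sigma^1_v\sigma^1_{v'}\rangle\langle\sigma^2_v\sigma^2_{v'}\rangle$. With (1), this yields
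$$\beta_c^1\le\beta_c^2=\beta_c^3. \tag{2}$$
When $J_1=J_2$, the three points coincide by symmetry, and they equal $\beta_{\rm sd}$ [ADG24]. Wegner [Weg72] and Wu and Lin [WL74] predicted that in all other cases there are two transitions. Our main result confirms this.

**Theorem 1.** *Let $J_1>J_2\ge J_3\ge0$ and $J_2>0$. Then $\beta_c^1<\beta_{\rm sd}<\beta_c^2=\beta_c^3$.*

The case $J_2=J_3$ is the main theorem of Aoun, Dober and Glazman [ADG24], which builds on work of Glazman and Peled [GP23]. Finer results on this symmetric model at its self-dual point appear in [DGO25, DAl26]. These works use the six-vertex model and its coupling with FK-percolation, which are not available when the three couplings are distinct. For distinct couplings, we know of two earlier results on the splitting. Pfister's comparison with the Ising model [Pfi82] applies when $J_1>J_2+J_3$, and the renormalisation analysis of Giuliani and Mastropietro [GM05] applies when $|J_3|$ is small.

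Our proof also covers negative couplings, and Theorem 1 is a consequence of the next statement.

**Theorem 2.** *Let $J_1\ge J_2\ge|J_3|$.*

*(i) If $J_1>J_2$, there is a nonempty open interval $I$ with the following property. For $\beta\in I$ there are $\alpha,C>0$ such that, in every state and for all $v,v'$,*
$$
\langle\sigma^1_v\sigma^1_{v'}\rangle\ge\alpha,\qquad|\langle\sigma^3_v\sigma^3_{v'}\rangle|\le\langle\sigma^2_v\sigma^2_{v'}\rangle\le Ce^{-\alpha\|v-v'\|}.
$$
*If $J_2+J_3>0$, one can take $I\ni\beta_{\rm sd}$.*

*(ii) If $J_1=J_2$, no state has exactly one ordered spin.*

Part (ii) is immediate from (1) and symmetry. No spin is ordered at small $\beta$, and if $J_2+J_3>0$ then all three are ordered at large $\beta$ by the Peierls argument. In that case, part (i) gives at least two transitions. For $J_3<0$, monotonicity in $\beta$ is not known, and we do not exclude further transitions. See [CS00, Dob23] for other results in this regime.

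As in [ADG24], the theorems follow from a finite-volume estimate at the self-dual point. Let $B_n=\mathbb L\cap[-n,n]^2$. The *maximal* boundary condition is the plus condition if $J_3\ge0$. If $J_3<0$, it fixes $\sigma^2=1$ on the boundary and leaves $\sigma^1$ free.

**Proposition 1.1.** *Let $J_1>J_2\ge|J_3|$ and $J_2+J_3>0$. There are $\alpha,C>0$ such that, for all $n$,*
$$\langle\sigma^2_0\rangle^{\max}_{B_n,\beta_{\rm sd}}\le Ce^{-\alpha n}.$$

To prove it, we use Wegner's observation [Weg72] that the self-dual AT model is an eight-vertex model. In the basis $++,+-,-+,--$, let
$$
R=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.
$$
The *antiperiodic transfer matrix* is indexed by $\xi,\xi'\in\{\pm\}^N$ and given by
$$
T(\xi',\xi)=\sum_{\mu\in\{\pm\}^N}\prod_{j=1}^NR(\mu_{j+1}\xi'_j,\ \mu_j\xi_j),\qquad\mu_{N+1}:=-\mu_1. \tag{3}
$$
Denote its spectral radius by $\Lambda_N$.

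**Theorem 3.** *Let $a=b>d\ge0$ and $c>2a+d$. There are $\kappa,\alpha>0$ such that, as $N\to\infty$ through even values,*
$$
\Lambda_N=\kappa^Ne^{-\tau}\big(1+O(e^{-\alpha N})\big),\qquad e^{-\tau}=2\sqrt x\,\prod_{m\ge1}\Big(\frac{1+x^{4m}}{1+x^{4m-2}}\Big)^2<1.
$$
*Here $x=e^{-\lambda}$, where $\lambda>0$ is given by Lemma 3.2 if $d>0$ and by $c=2a\cosh(\lambda/2)$ if $d=0$.*

The formula for the interfacial tension $\tau$ is Baxter's [Bax73]. Batchelor, Baxter, O'Rourke and Yung [BBOY95] rederived it for $d=0$ from antiperiodic boundary conditions, and our computation follows their scheme. They assume that a certain auxiliary matrix is invertible, and that the pattern of Bethe roots seen at low temperature persists. We avoid the first assumption and prove a version of the second. For the algebraic theory of the twisted eight-vertex model, see [NT15].

**Organisation of the article.** Section 2 derives Theorems 1 and 2 from Proposition 1.1 through the random-cluster representation. Section 3 relates the AT and eight-vertex models and recalls the elliptic parametrisation. Theorem 3 is proved in Section 4, and Proposition 1.1 in Section 5. The appendix checks a theta function identity.

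## 2 From Proposition 1.1 to Theorems 1 and 2

Except in the last paragraph of the proof of Theorem 2, we assume from now on that $J_1>J_2$ and $J_2+J_3>0$.

### 2.1 The random-cluster representation

We recall the ATRC representation of [CM97, PV97]. We normalise the weight of an edge $vv'$ to be $W(s,t)$, where $s=\sigma^1_v\sigma^1_{v'}$, $t=\sigma^2_v\sigma^2_{v'}$ and
$$W(+,+)=1,\quad W(+,-)=w_1,\quad W(-,+)=w_2,\quad W(-,-)=w_3.$$
Then $W=r_{00}+r_{10}\mathbf 1_{s=+}+r_{01}\mathbf 1_{t=+}+r_{11}\mathbf 1_{s=t=+}$, with
$$r_{00}=w_3,\quad r_{10}=w_1-w_3,\quad r_{01}=w_2-w_3,\quad r_{11}=1-w_1-w_2+w_3.$$
Equation (SD) reads $r_{11}=2r_{00}$. Near $\beta_{\rm sd}$ all four weights are therefore positive, except that $r_{01}=0$ when $J_2=J_3$.

The ATRC measure on pairs $\omega_1,\omega_2\in\{0,1\}^{E_\Omega}$ is
$$
\phi^{\eta_1,\eta_2}_{\Omega,r}(\omega_1,\omega_2)\propto2^{k^{\eta_1}(\omega_1)+k^{\eta_2}(\omega_2)}\prod_er_{\omega_1(e)\omega_2(e)}.
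$$
Here $\eta_i$ is a partition of $\partial\Omega$, and $k^{\eta_i}$ counts clusters after the vertices in each block are identified. The AT measure is recovered by giving each $\omega_i$-cluster an independent uniform sign $\sigma^i$. A plus condition for $\sigma^i$ corresponds to wiring the boundary in $\omega_i$ and giving its cluster the sign $+$. Thus correlations of $\sigma^i$ are connection probabilities of $\omega_i$, for $i=1,2$.

**Monotonicity.** The quantity $r_{00}r_{11}-r_{10}r_{01}=w_3-w_1w_2$ has the sign of $J_3$. If $J_3\ge0$, we order configurations by $(\omega_1,\omega_2)$. If $J_3<0$, we order them by $(1-\omega_1,\omega_2)$. In both cases each factor of the density satisfies the FKG lattice condition, so the FKG inequality holds.

Let $\phi^{\max}_\Omega$ be the measure in which $\omega_2$ is wired, and $\omega_1$ is wired if $J_3\ge0$ and free if $J_3<0$. It is the largest ATRC measure on $\Omega$, and exchanging free with wired gives the smallest. Conditioning on the edges outside a subgraph induces a boundary condition on it. Hence, for any ATRC measure $\phi$ on a graph containing $\Omega$,
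$$
\phi(\,\cdot\mid\text{edges outside }\Omega)\le_{\rm st}\phi_\Omega^{\max}. \tag{CBC}
$$
We also use *finite energy*: given all other edges, an edge takes any value of positive weight with probability at least $\delta=\delta(r)>0$.

**Duality.** Let $\mathbb L^*=\mathbb Z^2\setminus\mathbb L$ and $\omega^*(e^*)=1-\omega(e)$. Take an ATRC measure on a box, with each layer free or wired. By Euler's formula, $(\omega_2^*,\omega_1^*)$ follows the ATRC measure on the dual box, with free and wired exchanged and with weights
$$
\hat r_{00}=r_{11}/2,\quad\hat r_{10}=r_{10},\quad\hat r_{01}=r_{01},\quad\hat r_{11}=2r_{00}.
$$
This map preserves $r_{00}r_{11}-r_{10}r_{01}$, so the same order applies to $\hat r$. At $\beta_{\rm sd}$ we have $\hat r=r$.

### 2.2 Finite-size criterion: proof of Theorems 1 and 2

Put $\pi_n(r)=\phi^{\max}_{B_n,r}(0\overset{\omega_2}{\longleftrightarrow}\partial B_n)$. This is the quantity in Proposition 1.1. The next lemma is the criterion used in [ADG24].

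**Lemma 2.1.** *If $4k\,\pi_k(r)<1$ for some $k\geq1$, then $\pi_n(r)$ decays exponentially in $n$.*

*Proof.* Suppose $0$ is connected to $\partial B_{n+k}$. Then $0$ is connected to $\partial B_k$ inside $B_k$, and one of the $4k$ vertices of $\partial B_k$ is connected to $\partial B_{n+k}$ by edges outside $B_k$. Two applications of (CBC) give $\pi_{n+k}\le4k\,\pi_k\pi_n$. Since $\pi_n$ is non-increasing, the claim follows. ∎

*Proof of Theorem 2(i).* By Proposition 1.1, $4k\pi_k<1$ at $\beta_{\rm sd}$ for some $k$. By continuity, this holds for both $r$ and $\hat r$ when $\beta$ lies in an open interval $I\ni\beta_{\rm sd}$. Fix $\beta\in I$. Lemma 2.1 for $r$, together with (CBC) and (1), gives the bounds on $\sigma^2$ and $\sigma^3$.

Let $\phi$ be a subsequential limit of the ATRC measures associated with the given state. By duality and comparison of boundary conditions, a dual vertex is connected to distance $n$ in $\omega_1^*$ with $\phi$-probability at most $\pi_n(\hat r)$. This decays exponentially. Hence $\omega_1^*$ has no infinite cluster. Moreover, for some $m$ and all $v$, the probability that an $\omega_1^*$-circuit surrounds $v$ without crossing an edge of $v+B_m$ is at most $1/4$.

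Given $v$ and $v'$, consider the event that neither is surrounded by an $\omega_1^*$-circuit avoiding the edges of both $v+B_m$ and $v'+B_m$. It has probability at least $1/2$ and depends only on the edges outside the two boxes. If it occurs and both boxes are fully $\omega_1$-open, then $v$ is connected to $v'$. By finite energy,
$$\langle\sigma^1_v\sigma^1_{v'}\rangle\ge\phi(v\overset{\omega_1}{\longleftrightarrow}v')\ge\tfrac12\delta^{8m^2}.$$

It remains to treat $J_2+J_3=0$. Given $\sigma^3$, the FK representation of $\sigma^1$ dominates Bernoulli percolation with parameter $\tanh\beta(J_1-J_2)$. For large $\beta$, therefore, $\sigma^1$ is ordered, and its disagreement edges are dominated by a subcritical Bernoulli percolation. Given $\sigma^1$, the field $\sigma^2$ interacts only across these edges. Its correlations thus decay exponentially. ∎

Theorem 1 follows from Theorem 2(i), monotonicity in $\beta$ and (2).

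## 3 The eight-vertex model and required input

### 3.1 From Ashkin–Teller to eight-vertex

At $\beta_{\rm sd}$, set
$$a=b=1-w_1=w_2+w_3,\qquad c=1+w_1,\qquad d=w_2-w_3. \tag{4}$$
Then $0\le d<a$ and $c-2a-d=2(w_1-w_2)>0$, so Theorem 3 applies.

For even $N$ and $M$, let $Z^{\rm rect}_{N,M}$ be the free partition function on $\mathbb L\cap([0,N]\times[0,M])$, with edge weights $W$. Let $Z^{\rm cyl}_{N,M}$ be that of the cylinder obtained by identifying the two vertical sides. Write $\Sigma_{N,M}$ for the sum of all entries of $T^M$, so that $\Sigma_{N,M}^{1/M}\to\Lambda_N$.

**Lemma 3.1.** *If $v$ lies on the bottom of the cylinder and $v'$ on its top, then*
$$
Z^{\rm cyl}_{N,M}\langle\sigma^2_v\sigma^2_{v'}\rangle^{\rm cyl}\le C_N\,2^{-NM/2}\,\Sigma_{N,M}.
$$
*Moreover, $2^{-NM/2}\Sigma_{N,M}\le C^{N+M}Z^{\rm rect}_{N,M}$.*

*Proof.* We have $2W(+,t)=c+at$ and $2W(-,t)=a+dt$. Expand the product over edges and sum over $\sigma^2$. For a graph $(V,E)$ and $S\subset V$, this gives
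$$
Z\,\Big\langle\prod_{v\in S}\sigma^2_v\Big\rangle=2^{|V|-|E|}\sum_{\sigma^1}\ \sum_{\gamma\subset E:\ \partial\gamma=S}{\rm wt}(\sigma^1,\gamma). \tag{5}
$$
Here $\partial\gamma$ is the set of vertices of odd degree. An edge outside $\gamma$ contributes $c$ to ${\rm wt}$ if $\sigma^1$ agrees on it, and $a$ otherwise. An edge of $\gamma$ contributes $a$ if $\sigma^1$ agrees on it, and $d$ otherwise.

On the rectangle, suppose that $\partial\gamma$ lies on the boundary. Extend $\sigma^1$ to a function $\varsigma$ on all integer points of the rectangle, by requiring $\varsigma|_{\mathbb L^*}$ to take values $\pm1$ and to change sign exactly across $\gamma$. There are two such extensions. Label each unit segment by the product of $\varsigma$ at its endpoints, times a fixed sign. This sign is $(-1)^{i+j}$ for the segment from $(i,j)$ to $(i,j+1)$, and $-(-1)^{i+j}$ for the segment from $(i,j)$ to $(i+1,j)$.

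Give a unit square with left, bottom, right and top labels $\mu,\xi,\mu',\xi'$ the weight $R(\mu'\xi',\mu\xi)$. This weight is $c$, $a$ or $d$ according as $\varsigma$ disagrees on none, one or both of the diagonals. The product over all squares is therefore ${\rm wt}(\sigma^1,\gamma)$. Conversely, a labelling of nonzero weight has product $1$ around each square, so it comes from exactly two functions $\varsigma$.

For the first bound, take $S=\{v,v'\}$ and cut the cylinder open. Every row contains an odd number of edges of $\gamma$, so $\varsigma|_{\mathbb L^*}$ takes opposite values on the two vertical sides. The labels on these sides are then opposite, and the labelling is counted in $\Sigma_{N,M}$.

For the second bound, sum (5) on the rectangle over all subsets $S$ of the boundary, and bound each correlation by $1$. ∎

### 3.2 Elliptic parametrisation

For $\ell>0$, define
$$
H(t)=\sum_{n\in\mathbb Z}(-1)^ne^{-2\ell(n+1/2)^2+(2n+1)t},\qquad\Theta(t)=\sum_{n\in\mathbb Z}(-1)^ne^{-2\ell n^2+2nt}.
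$$
These are the Jacobi functions $-i\vartheta_1(it)$ and $\vartheta_4(it)$ with nome $e^{-2\ell}$; see [WW27] for the facts used below. Both are positive on $(0,\ell)$. Let $\chi=(\chi_+,\chi_-)^{\mathsf T}=(H,\Theta)^{\mathsf T}$, and let $X$ be the matrix exchanging the two coordinates. The series give
$$
\chi(-t)=\chi(t+i\pi)=\binom{-H(t)}{\Theta(t)},\qquad\chi(t+\ell)=e^{t+\ell/2}\binom{\Theta(t)}{-H(t)}. \tag{6}
$$
In particular,
$$X\chi(\ell/2)=\chi(\ell/2),\qquad\chi(t+\ell+i\pi)=-e^{t+\ell/2}X\chi(t). \tag{7}$$
The function $h(t)=\Theta(0)H(t)\Theta(t)$ has simple zeros on $\ell\mathbb Z+i\pi\mathbb Z$ and no others.

For $0<\lambda<\ell$, let $R(u)$ and $T(u)$ be the matrices built from Baxter's weights
$$
\begin{aligned}
a(u)&=\Theta(\lambda)H(u)\Theta(\lambda-u),&b(u)&=\Theta(\lambda)\Theta(u)H(\lambda-u),\\
c(u)&=H(\lambda)\Theta(u)\Theta(\lambda-u),&d(u)&=H(\lambda)H(u)H(\lambda-u).
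\end{aligned}
$$

**Lemma 3.2.** *If $a=b>d>0$ and $c>2a+d$, then $(a,b,c,d)$ is proportional to these weights at $u=\lambda/2$, for some $0<\lambda<2\ell/3$.*

*Proof.* Let $k\in(0,1)$ be the elliptic modulus of nome $e^{-2\ell}$ and $K$ its quarter period. The function $\rho(t)=H(t)/\Theta(t)=-i\sqrt k\,{\rm sn}(2iKt/\pi)$ increases from $0$ to $\infty$ on $(0,\ell)$, and $\rho(t)\rho(\ell-t)=1$. We need
$$\rho(\lambda/2)^2=d/c,\qquad\rho(\lambda)/\rho(\lambda/2)=c/a.$$
For each $k$, the first equation determines $\lambda\in(0,\ell)$. The duplication formula for ${\rm sn}$ turns the second into
$$(c^2-d^2)^2=4a^2\big(c^2+d^2+(k+k^{-1})cd\big).$$
This has a solution $k\in(0,1)$ because $c-d>2a$. Finally, $\rho(\lambda)\rho(\lambda/2)=d/a<1$ gives $\lambda/2<\ell-\lambda$. ∎

We quote one result from the theory of solvable models, the Yang–Baxter equation [Bax72; Bax82, Section 10.4]. With $\tilde R(t)=R(\lambda-t)$, it states that
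$$\tilde R_{12}(s-t)\tilde R_{13}(s)\tilde R_{23}(t)=\tilde R_{23}(t)\tilde R_{13}(s)\tilde R_{12}(s-t).$$
Now $T(u)={\rm tr}_0[X_0R_{0N}(u)\cdots R_{01}(u)]$. The matrix $R$ commutes with $X\otimes X$ and is invertible for generic $u$. The usual argument therefore gives
$$T(u)T(u')=T(u')T(u)\qquad\text{for all }u,u'\in\mathbb C. \tag{8}$$

## 4 Interfacial tension: proof of Theorem 3

In this section, $N$ is even and $0<\lambda<2\ell/3$. We write
$$z=e^{u-\lambda/2},\qquad x=e^{-\lambda},\qquad p=-e^{-\ell},$$
and regard $2\pi i$-periodic functions of $u$ as functions of $z\in\mathbb C\setminus\{0\}$.

### 4.1 A functional relation for the leading eigenvalue

An entry of $T(\lambda/2)$ is positive exactly when $\prod_j\xi_j\xi_j'=-1$, so this matrix is irreducible. Let $\psi$ be its positive left eigenvector, normalised by $\max\psi=1$. It depends continuously on $(\lambda,\ell)$. Since the Perron–Frobenius eigenvalue is simple, (8) gives
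$$\psi T(u)=\Lambda(z)\psi,$$
where $\Lambda$ is holomorphic and $\Lambda(1)=\Lambda_N$.

We record three symmetries.

- The matrix $T$ commutes with the shift $\xi\mapsto(-\xi_N,\xi_1,\dots,\xi_{N-1})$. So $\psi$ is invariant under this shift, and hence under $\xi\mapsto-\xi$.
- Reversing the order of the sites and flipping all the $\mu_j$ exchanges $a$ and $b$. Reversal thus conjugates $T(u)$ to $T(\lambda-u)$. So $\psi$ is invariant under reversal, and $\Lambda(1/z)=\Lambda(z)$.
- Each nonzero term of (3) has an odd number of factors $c,d$, and hence an odd number of factors $a,b$. So $T(u+i\pi)=-T(u)$, and $\Lambda(-z)=-\Lambda(z)$.

The last two imply that
$$\Lambda(i)=\Lambda(-i)=0. \tag{9}$$

Let $t_j=\ell/2$ for odd $j$ and $t_j=\lambda-\ell/2$ for even $j$. Define
$$Y(z)=\bigotimes_{j=1}^N\chi(u-t_j),\qquad Q(z)=\psi\cdot Y(z).$$

**Lemma 4.1.** *The function $Q$ is not identically zero, and*
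$$\Lambda(z)Q(z)=h(u)^NQ(-xz)-h(\lambda-u)^NQ(-z/x), \tag{10}$$
$$Q(-1/z)=Q(z),\qquad Q(z/p)=|p|^{-N/2}z^NQ(z). \tag{11}$$
*It has exactly $N$ zeros modulo $p^{\mathbb Z}$, and two of them are $x^{1/2}$ and $-x^{-1/2}$.*

*Proof.* At $u=(\lambda+\ell)/2$ all entries of $Y$ are positive, so $Q\not\equiv0$.

For (10), we use Baxter's pair-propagation identity, which is checked in the appendix:
$$R(u)\,\big[\chi(t)\otimes\chi(u-t)\big]=h(u)\,\chi(\lambda-t)\otimes\chi(\lambda-u+t). \tag{12}$$
With the weights evaluated at $u$, and $H,\Theta$ at $u-t$, put
$$
G^+(u,t)=\begin{pmatrix}aH&d\Theta\\c\Theta&bH\end{pmatrix},\qquad G^-(u,t)=\begin{pmatrix}b\Theta&cH\\dH&a\Theta\end{pmatrix}.
$$
Their adjugates satisfy ${\rm adj}\,G^\pm(u,t)=\mp G^\pm(\lambda-u,\lambda-t)$. Thus (12) and (6) give
$$
\begin{aligned}
G^\pm(u,t)\,\chi(t)&=h(u)\,\chi_\pm(u-\lambda+i\pi-t)\,\chi(\lambda-t),\\
{\rm adj}\,G^\pm(u,t)\,\chi(\lambda-t)&=h(\lambda-u)\,\chi_\pm(u+\lambda+i\pi-t)\,\chi(t).
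\end{aligned}
$$
The $\xi$-entry of $T(u)Y(z)$ is the trace of $G=XG^{\xi_N}(u,t_N)\cdots G^{\xi_1}(u,t_1)$. Note that $t_{j+1}=\lambda-t_j$, that $X$ fixes $\chi(t_1)$, and that ${\rm adj}\,X=-X$. Hence $\chi(t_1)$ is an eigenvector of $G$ with eigenvalue $h(u)^NY_\xi(-xz)$, and of ${\rm adj}\,G$ with eigenvalue $-h(\lambda-u)^NY_\xi(-z/x)$. Since $G+{\rm adj}\,G=({\rm tr}\,G)\,{\rm Id}$, the trace is the sum of these two numbers. Pairing with $\psi$ proves (10).

By (6), $Y(-1/z)$ is $Y(z)$ with the sites reversed. By (7), $Y(z/p)=|p|^{-N/2}z^NX^{\otimes N}Y(z)$. The symmetries of $\psi$ now give (11), and the argument principle gives the number of zeros.

Finally, take $u=0$ in (10) and use (11):
$$\big(\Lambda(x^{1/2})+h(\lambda)^N\big)\,Q(x^{1/2})=0.$$
The first factor is positive because $T(0)$ has nonnegative entries. So $Q(-x^{-1/2})=Q(x^{1/2})=0$. ∎

### 4.2 A self-improving estimate

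Fix $\varepsilon>0$ and consider the convex parameter set
$$\mathcal P=\{(\lambda,\ell):\ \lambda/2\ge4\varepsilon,\ \ \ell-3\lambda/2\ge4\varepsilon\}.$$
For the rest of Section 4, the constants $C,\alpha>0$ depend only on $\varepsilon$. Define
$$F(z)=\frac{h(u)^NQ(-xz)}{h(\lambda-u)^NQ(-z/x)}.$$
By (11), $F(-1/z)=1/F(z)$. For a given $N$, call a point of $\mathcal P$ *good* if:

- **(G1)** $Q$ has $N-2$ zeros, counted with multiplicity, in the annulus $\mathcal A=\{e^{-\varepsilon}\le|z|\le e^\varepsilon\}$;
- **(G2)** $|F|\le1/2$ on the circle $|z|=e^{-\varepsilon}$.

We first draw some consequences of (G1) alone. Call the zeros in $\mathcal A$ $z_1,\dots,z_{N-2}$, and put $z_{N-1}=x^{1/2}$ and $z_N=-x^{-1/2}$. These represent all zeros of $Q$ modulo $p^{\mathbb Z}$, and $|\prod_jz_j|=1$ by (11). In the region $|\log|z||<4\varepsilon$, neither the numerator nor the denominator of $F$ vanishes. By (10), the zeros of $F-1$ in this region are exactly those of $\Lambda Q$.

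Let $\theta(y)=\prod_{n\ge0}(1-p^ny)(1-p^{n+1}/y)$. It satisfies $\theta(py)=\theta(1/y)=-\theta(y)/y$. For $|p|<|y|<1$,
$$
\log\theta(y)=-\sum_{m\ne0}\frac{y^m}{m(1-p^m)}=-\sum_{m\ne0}\frac{p^my^{-m}}{m(1-p^m)}. \tag{13}
$$
Comparing zeros and multipliers, Liouville's theorem gives
$$
Q(z)\propto z^{-N/2}\prod_{j=1}^N\theta(z/z_j),\qquad h(u)\propto e^u\,\theta(e^{-u})\,\theta(-e^{-u}). \tag{14}
$$
Therefore, with $\zeta=\prod_jz_j$,
$$
F(z)=\zeta z^N\left[\frac{\theta(\sqrt x/z)\,\theta(-\sqrt x/z)}{\theta(\sqrt xz)\,\theta(-\sqrt xz)}\right]^N\prod_{j=1}^N\frac{\theta(-xz/z_j)}{\theta(-xz_j/z)}.
$$
For $|\log|z||<4\varepsilon$, the expansion (13) applies to every factor. We obtain
$$
F(z)=\zeta z^N\exp\Big(-\sum_{m\ne0}\frac{A_m}mz^{-m}\Big),\qquad A_m=NL_m-K_mP_m, \tag{15}
$$
where
$$
P_m=\sum_{j=1}^Nz_j^m,\qquad K_m=\frac{(-x)^m-(-p/x)^m}{1-p^m},\qquad L_m=2\cdot\mathbf 1_{m\text{ even}}\,\frac{x^{m/2}-p^mx^{-m/2}}{1-p^m}.
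$$
Both $K_m$ and $L_m$ are even in $m$, and
$$
1+K_m=\frac{(1+(-x)^m)(1-(-p/x)^m)}{1-p^m},\qquad\frac{L_m}{1+K_m}=\frac{\mathbf 1_{m\text{ even}}}{\cosh(m\lambda/2)}. \tag{16}
$$
On $\mathcal P$ we have $1+K_m\ge1/C$ and $|K_m|\le Ce^{-(\lambda/2+4\varepsilon)|m|}$.

The next lemma uses a contour-integral device familiar from [KBP91, DdV92].

**Lemma 4.2.** *At a good point, the only zeros of $\Lambda$ in $\mathcal A$ are simple zeros at $\pm i$. Moreover,*
$$|F(z)|\le Ce^{-\alpha N}\qquad\text{for }e^{-2\varepsilon}\le|z|\le e^{-\varepsilon}.$$

*Proof.* By (G2), $F-1$ has winding number $0$ on the inner boundary of $\mathcal A$. On the outer boundary $|F|\ge2$, so $F-1$ has the same winding number as $F$, which is $N$ by (15). Hence $\Lambda Q$ has exactly $N$ zeros in $\mathcal A$, all in the interior. By (9) and (G1), they are $z_1,\dots,z_{N-2},i,-i$. This proves the first claim.

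Put $S_m=z_{N-1}^m+z_N^m$ and $I_m=i^m+(-i)^m$. Integrate $\frac1{2\pi i}z^m\,d\log(F-1)$ over $\partial\mathcal A$, writing $F-1=F\cdot(1-1/F)$ on the outer circle. This gives
$$P_m-S_m+I_m=A_m+E_m,$$
where
$$
E_m=\frac1{2\pi i}\oint_{|z|=e^\varepsilon}z^m\,d\log(1-1/F)-\frac1{2\pi i}\oint_{|z|=e^{-\varepsilon}}z^m\,d\log(1-F).
$$
Both logarithms are single-valued. Substituting for $A_m$ and integrating by parts, we get
$$
(1+K_m)P_m=NL_m+S_m-I_m+E_m,\qquad|E_m|\le4|m|e^{\varepsilon|m|}\max_{|z|=e^{-\varepsilon}}|F|. \tag{17}
$$
Since $|S_m|\le2e^{\lambda|m|/2}$, it follows that
$$
\Big|A_m-\frac{NL_m}{1+K_m}\Big|=\frac{|K_m|}{1+K_m}\,|S_m-I_m+E_m|\le Ce^{-4\varepsilon|m|}.
$$
Insert this into (15), and write $z=e^s$. For $|{\rm Re}\,s|\le2\varepsilon$,
$$
\big|\log|F(e^s)|-N\,{\rm Re}\,\Phi(s)\big|\le C,\qquad\Phi(s)=s+\sum_{n\ge1}\frac{\sinh2ns}{n\cosh n\lambda}.
$$
The real part of $\Phi$ vanishes on the imaginary axis. By Poisson summation,
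$$
\Phi'(s)=\sum_{n\in\mathbb Z}\frac{e^{2ns}}{\cosh n\lambda}=\frac\pi\lambda\sum_{n\in\mathbb Z}\frac1{\cos\big(\pi(s+i\pi n)/\lambda\big)}.
$$
Each term on the right has positive real part when $|{\rm Re}\,s|<\lambda/2$. Also, $\Phi'$ is $i\pi$-periodic, and it tends to $1$ uniformly on $|{\rm Re}\,s|\le2\varepsilon$ as $\lambda\to\infty$. So ${\rm Re}\,\Phi'$ is bounded below on this strip by a positive constant, uniformly in $\lambda\ge8\varepsilon$. The bound on $F$ follows. ∎

### 4.3 Continuation from low temperature

We now argue by continuity in the parameters, as is done for the six-vertex model in [YY66, DGHMT21].

**Lemma 4.3.** *For even $N\ge N_0(\varepsilon)$, every point of $\mathcal P$ is good.*

*Proof.* Fix $N$ such that $Ce^{-\alpha N}<1/2$ in Lemma 4.2 and $e^{-\varepsilon N}<1/2$. The function $Q$ depends continuously on $(\lambda,\ell)$ and never vanishes identically. Under (G1), the denominator of $F$ has no zero in $\mathcal A$. By Hurwitz's theorem, the set of good points is therefore closed. It is also open in $\mathcal P$: at a good point, the zeros in (G1) lie in the interior of $\mathcal A$, and (G2) is strict by Lemma 4.2. It remains to find one good point.

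Take $\ell=2\lambda$ and let $\lambda\to\infty$, with $N$ fixed. At $u=\lambda/2$ we have
$$a:b:c:d=\varrho:\varrho:1:\varrho^2,\qquad\varrho:=\rho(\lambda/2)\sim\sqrt x.$$
In other words, a nonzero entry $R(\mu'\xi',\mu\xi)$ equals $c\,\varrho^{\mathbf 1\{\mu=\xi\}+\mathbf 1\{\mu'\ne\xi\}}$.

For $\xi\in\{\pm\}^N$, let $k(\xi)$ be the number of $j\le N$ with $\xi_j=\xi_{j+1}$, where $\xi_{N+1}=-\xi_1$. This number is odd. For each such $j$, either $\mu_{j+1}\ne\xi_j$ or $\mu_{j+1}=\xi_{j+1}$. Hence
$$T(\xi',\xi)\le2c^N\varrho^{k(\xi)}.$$
The configurations with $k=1$ form one orbit of the shift, and the entry of $T$ from such a configuration to its shift is at least $c^N\varrho$. So $\Lambda_N\ge c^N\varrho$, and the eigenvector equation gives $\psi(\xi)=O(\varrho^{k(\xi)-1})$. In particular, $\psi=1$ on this orbit once $\lambda$ is large.

Locally uniformly in $z$, we have $\Theta(u-t_j)\to1$. Also, $H(u-t_j)\sim-\varrho/z$ for odd $j$, and $H(u-t_j)\sim\varrho z$ for even $j$. A configuration with $n$ plus signs has $k\ge N-1-2n$. Its contribution to $Q$ is therefore
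$$O(\varrho^{n+k-1}),\qquad\text{where}\quad n+k-1\ge\tfrac N2-1+\tfrac{k-1}2.$$
The smallest exponent, $N/2-1$, occurs only for $k=1$ and $n=N/2-1$. The plus signs then sit at $2,4,\dots,2j$ and at $2j+3,2j+5,\dots,N-1$, for some $0\le j<N/2$. Thus
$$\varrho^{1-N/2}Q(z)\longrightarrow(-z)^{1-N/2}\sum_{j=0}^{N/2-1}(-z^2)^j.$$
The limit has $N-2$ zeros on the unit circle, so (G1) holds for large $\lambda$. Then (15) applies, with $|A_m|\le CNx^{|m|/2}$. Hence $|F|\to e^{-\varepsilon N}$ uniformly on the inner circle, and (G2) holds as well. ∎

### 4.4 Proof of Theorem 3

Suppose first that $d>0$. By Lemma 3.2, we may assume that $T=T(\lambda/2)$, with $(\lambda,\ell)\in\mathcal P$ for some $\varepsilon$. Let $N$ be large. By Lemmas 4.2 and 4.3, the only zeros of $\Lambda$ with $|\log|z||\le2\varepsilon$ are the simple zeros $\pm i$. On the circle $|z|=e^{2\varepsilon}$, (10) gives
$$\Lambda(z)=h(u)^N\,\frac{Q(-xz)}{Q(z)}\,\big(1+O(e^{-\alpha N})\big).$$

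Apply (14), and write $\theta(z/z_j)=-(z/z_j)\theta(z_j/z)$ for $j<N$. Then (13) applies to all factors, and on this circle
$$
\log\Big|\frac{Q(-xz)}{Q(z)}\Big|=(N-1)\Big(\frac\lambda2-\log|z|\Big)+{\rm Re}\sum_{m\ne0}\frac{z^{-m}}m\Big[\frac{1-(-p/x)^m}{1-p^m}P_m-z_N^m\Big].
$$
Since $S_m=(1+(-x)^m)z_N^m$, equations (16) and (17) show that the square bracket equals
$$\frac{NL_m-I_m+E_m}{1+(-x)^m}.$$
By (17) and Lemma 4.2, the terms $E_m$ contribute $O(e^{-\alpha N})$ in total. Therefore
$$\log|\Lambda(z)|=Ng_1(z)+g_0(z)+O(e^{-\alpha N})\qquad\text{on }|z|=e^{2\varepsilon}, \tag{18}$$
where $g_1$ is continuous and independent of $N$, and
$$
\begin{aligned}
g_0(z)&=\log|z|-\frac\lambda2-{\rm Re}\sum_{n\ne0}\frac{(-1)^nz^{-2n}}{n(1+x^{2n})}\\
&=\log\big|\sqrt x\,(z+z^{-1})\big|+{\rm Re}\sum_{n\ge1}\frac{(-1)^nx^{2n}(z^{2n}+z^{-2n})}{n(1+x^{2n})}.
\end{aligned}
$$

The second expression defines $g_0$ for $x<|z|<1/x$. The function $\log|\Lambda|-g_0$ is harmonic on $|\log|z||\le2\varepsilon$, because the singularities at $\pm i$ cancel. It is invariant under $z\mapsto1/z$, so (18) gives its values on both boundary circles. By the maximum principle, there is $\kappa>0$, independent of $N$, such that
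$$\big|\log\Lambda_N-N\log\kappa-g_0(1)\big|\le Ce^{-\alpha N}. \tag{19}$$

Expanding $1/(1+x^{2n})$ as a geometric series gives
$$e^{g_0(1)}=2\sqrt x\prod_{j\ge1}(1+x^{2j})^{2(-1)^j}=e^{-\tau}.$$
By Jacobi's product formula [WW27], $e^{-2\tau}$ is the elliptic modulus of nome $x^2$. In particular, $\tau>0$.

For $d=0$, fix $\lambda$ with $c=2a\cosh(\lambda/2)$ and let $\ell\to\infty$. After rescaling, the weights at $u=\lambda/2$ converge to $(a,a,c,0)$, and each $\Lambda_N$ converges to its positive value at $d=0$. The constants in (19) and the threshold for $N$ do not depend on $\ell$. Hence the rescaled $\log\kappa$ stays bounded, and (19) passes to the limit along a subsequence. ∎

## 5 Proof of Proposition 1.1

Fix $\beta=\beta_{\rm sd}$, and take $\kappa$ and $\tau$ from Theorem 3 for the weights (4). Theorem 3 concerns a cylinder, whereas the maximal boundary condition could a priori select a different phase. We compare the two using reflection positivity [FILS78].

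Let $n$ be a multiple of $4$, and let $M$ be even. Let $\phi_{n,M}$ be the ATRC measure on $\mathbb L\cap([-3n,3n]\times[0,M])$ with the maximal boundary condition on the union of the two vertical sides, and the free one elsewhere. Let $\mathcal V$ be the event that $\omega_2$ crosses $[-n,n]\times[0,M]$ from bottom to top.

**Lemma 5.1.** *We have*
$$\limsup_{n\to\infty}\ \limsup_{M\to\infty}\ \frac1M\log\phi_{n,M}(\mathcal V)\le-\frac\tau2.$$

*Proof.* Let $V$ be the matrix of AT partition functions on $\mathbb L\cap([0,2]\times[0,M])$, indexed by the spins in columns $0$ and $2$. Reflection in the middle column shows that $V=UU^{\mathsf T}$ for a real matrix $U$. So $V$ is positive semidefinite.

Let $\mathbf b$ be the indicator of the column configurations allowed by the maximal boundary condition, and set
$$f_n=\lim_{M\to\infty}\frac1M\log\langle\mathbf b,V^n\mathbf b\rangle.$$
The limit exists by the Perron–Frobenius theorem, applied in the vertical direction. Let $f=\lim\frac1{NM}\log Z^{\rm rect}_{N,M}$.

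Cutting along a column, or changing the boundary condition on a column, changes the logarithm of a partition function by $O(M)$. Thus $f_n$ is additive up to a bounded error, and $f_n-2nf$ is bounded. Positive semidefiniteness and the Cauchy–Schwarz inequality show that this sequence is convex. It therefore converges, and
$$f_{3n}-f_{2n}=2nf+o(1). \tag{20}$$

Each entry of $V^n$ is a sum of nonnegative weights, over spins and compatible ATRC configurations on $[-n,n]\times[0,M]$. Restrict this sum to $\mathcal V$ and call the resulting matrix $D$. Then
$$
\phi_{n,M}(\mathcal V)=\frac{\langle V^n\mathbf b,DV^n\mathbf b\rangle}{\langle\mathbf b,V^{3n}\mathbf b\rangle}\le\|D\|\,\frac{\langle\mathbf b,V^{2n}\mathbf b\rangle}{\langle\mathbf b,V^{3n}\mathbf b\rangle}. \tag{21}
$$
We have $0\le D\le V^n$ entrywise, and ${\rm tr}(DV^n)$ is the total weight of $\mathcal V$ on the cylinder of circumference $4n$. Hence
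$$
\|D\|^2\le{\rm tr}(DD^{\mathsf T})\le{\rm tr}(DV^n)\le\sum_{v,v'}Z^{\rm cyl}_{4n,M}\langle\sigma^2_v\sigma^2_{v'}\rangle^{\rm cyl},
$$
where $v$ runs over the bottom row and $v'$ over the top row. The first bound of Lemma 3.1 and Theorem 3 give
$$\limsup_{M\to\infty}\frac1M\log\|D\|\le2n\log\frac\kappa{\sqrt2}-\frac\tau2+o(1).$$
The second bound of Lemma 3.1 gives $\log(\kappa/\sqrt2)\le f$. Substituting these two inequalities and (20) into (21) proves the lemma. ∎

*Proof of Proposition 1.1.* By Lemma 2.1, it suffices to rule out that $\pi_k\ge1/(4k)$ for all $k$. Assume that this holds. We contradict Lemma 5.1 by a standard gluing of connections, as in [DST17].

Put $m=n/2$ and $k=2n^2$. Under $\phi^{\max}_{B_k}$, some vertex of $\partial B_m$ is $\omega_2$-connected to $0$ inside $B_m$ with probability at least $(16km)^{-1}=(16n^3)^{-1}$. By the symmetries of the box, the same holds for all four vertices $(\pm j,\pm m)$, for some $0\le j\le m$.

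Let $\Pi=\mathbb L\cap([-3n,3n]\times[0,n^2])$. For $0\le i\le2n$, put $v_i=(0,im)$ if $i$ is odd, and $v_i=(j,im)$ if $i$ is even. Consider the following $2n$ increasing events:

- $v_1$ is $\omega_2$-connected to $v_0$ inside $v_1+B_m$;
- $v_i$ is $\omega_2$-connected to $v_{i+1}$ inside $v_i+B_m$, for $1\le i<2n$.

These boxes lie in $[-n,n]\times[0,n^2]$, and $\Pi\subset v_i+B_k$. By (CBC) and the FKG inequality,
$$
\phi^{\max}_\Pi\big(\omega_2\text{ crosses }[-n,n]\times[0,n^2]\text{ vertically}\big)\ge(16n^3)^{-2n}. \tag{22}
$$

Now take $M=q(n^2+2)+2$. Divide the strip into $q$ translates of $\Pi$ and $q+1$ horizontal bands of height $2$, placed alternately. Require every edge in the bands to take its largest value, which is $(1,1)$ if $J_3\ge0$ and $(0,1)$ if $J_3<0$. By finite energy, this has probability at least $\delta^{12n(q+1)}$.

Given this event, the configurations in the translates of $\Pi$ are independent, each with law $\phi^{\max}_\Pi$. If each contains the crossing in (22), then $\mathcal V$ occurs. Letting $q\to\infty$, we get
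$$
\limsup_{M\to\infty}\frac1M\log\phi_{n,M}(\mathcal V)\ge-\frac{12n\log(1/\delta)+2n\log(16n^3)}{n^2+2}.
$$
The right-hand side tends to $0$ as $n\to\infty$. Since $\tau>0$, this contradicts Lemma 5.1. ∎

## Appendix: Proof of (12)

Fix a generic $u$, and let $\Delta(t)$ be the difference of the two sides of (12). At $t=u$, the left-hand side is
$$\Theta(0)\,\big(d\,\Theta(u),\ b\,H(u),\ c\,H(u),\ a\,\Theta(u)\big)^{\mathsf T}=h(u)\,\chi(\lambda-u)\otimes\chi(\lambda).$$
So $\Delta(u)=0$. Since $R$ commutes with the exchange of the two tensor factors, $\Delta(0)=0$ as well.

Let $\mathsf Z={\rm diag}(-1,1)$ and $\mathsf J=X\mathsf Z$. The matrix $R$ commutes with $\mathsf Z\otimes\mathsf Z$ and with $\mathsf J\otimes\mathsf J$. By (6),
$$
\Delta(t+i\pi)=(\mathsf Z\otimes\mathsf Z)\Delta(t),\qquad\Delta(t+\ell)=-e^{2t-u+\ell}(\mathsf J\otimes\mathsf J)\Delta(t).
$$
Thus each component of $\Delta$ is an entire function that is multiplied by $\pm1$ under $t\mapsto t+i\pi$, and by $e^{4t-2u+4\ell}$ under $t\mapsto t+2\ell$. Unless it vanishes identically, such a function has exactly two zeros modulo $2\ell\mathbb Z+i\pi\mathbb Z$. But $\Delta$ vanishes at $0$, $u$, $\ell$ and $u+\ell$. So $\Delta\equiv0$, and (12) extends to all $u$ by continuity. ∎
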